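\documentclass[11pt]{article}
\usepackage{fullpage,times}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\def\eps{\epsilon}
\newcommand{\polylog}{{\rm polylog}}
\newcommand{\poly}{{\rm poly}}
\newcommand{\Ball}{{\rm Ball}}
\newcommand{\up}{{\rm up}}
\newcommand{\nxt}{{\rm next}}
\newcommand{\cut}{{\rm cut}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{remark}{Remark}

\begin{document}

\title{Approximate Shortest Paths in Polynomial Time \\ and Polylogarithmic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The distance between two vertices of an $n$-vertex graph can be computed in polynomial time, and it can be computed in $O(\log^2 n)$ space. No algorithm is known to achieve both. Even for unweighted undirected graphs the problem is NL-complete, and the best space bound known for polynomial time is $n/2^{\Theta(\sqrt{\log n})}$.

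We show that in undirected graphs an arbitrarily small constant error removes the difficulty. For every fixed $\eps>0$ we give a {\em deterministic} algorithm that $(1+\eps)$-approximates distances in weighted undirected graphs in {\em polynomial time and polylogarithmic space simultaneously}. This extends Nisan's theorem, that undirected connectivity is in the class SC, from connectivity to distances.

The algorithm builds an implicit hierarchy of hopsets and emulators. Its main new tool, which applies to directed graphs as well, follows a distance while the edge weights change slowly. The error of this tool is linear in the logarithm of the graph size, with no further factor for the depth of the recursion.
\end{abstract}

\section{Introduction}

\subsection{Shortest Paths with Small Memory}

Let $G=(V,E,w)$ be a weighted undirected graph on $n$ vertices, given in read-only memory. We wish to estimate the distance $d_G(s,t)$ using little working space. Dijkstra's algorithm is fast, but it stores a value for every vertex. Savitch's recursion \cite{S70} needs only $O(\log^2 n)$ bits, but takes $n^{\Theta(\log n)}$ time. The problems that admit polynomial time and polylogarithmic space at once form the class SC.

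Undirected {\em connectivity} is well understood from this point of view. Aleliunas et al.\ \cite{AKLLR79} solved it in randomized logarithmic space, Nisan \cite{N94} placed it in SC, and Reingold \cite{R08} placed it in deterministic logarithmic space. These algorithms do not estimate distances, because the walks they follow may be polynomially longer than a shortest path. In fact, exact undirected distance is as hard as directed reachability: a layered digraph has a path from its first layer to its last precisely when the undirected distance between them equals the number of steps between the layers.

For directed reachability, the best space bound of a polynomial-time algorithm is $n/2^{\Theta(\sqrt{\log n})}$. It is due to Barnes, Buss, Ruzzo and Schieber \cite{BBRS98}, and it is tight in a restricted model \cite{EPA99}; see \cite{CDKMR26} for a recent account. Tantau \cite{T07} initiated a systematic study of approximation in logarithmic space, with shortest paths among its main examples. For general undirected graphs, we know of no published polynomial-time algorithm that approximates distances within any constant factor in $n^{1-\Omega(1)}$ space.

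We prove that {\em for every fixed $\eps>0$, distances in undirected graphs can be $(1+\eps)$-approximated deterministically in polynomial time and $\polylog(n)$ space} (Theorem~\ref{thm:main}). Table~\ref{table:comp} compares this with earlier results. The same bounds for directed graphs, or for $\eps=n^{-\Omega(1)}$, would imply ${\rm NL}\subseteq{\rm SC}$. Our algorithm reports a length, not a path. Its exponents are very large, and we make no attempt to reduce them. Whether logarithmic space suffices remains open.

\begin{table}[h]
\centering\small
\begin{tabular}{|l|l|l|l|}
\hline
Reference & Problem & Time & Space (bits)\\ \hline
Dijkstra & exact distance & $\poly(n)$ & $O(n\log n)$\\
\cite{S70} & exact distance & $n^{O(\log n)}$ & $O(\log^2 n)$\\
\cite{BBRS98} & directed reachability & $\poly(n)$ & $n/2^{\Theta(\sqrt{\log n})}$\\
\cite{N94} & undirected connectivity & $\poly(n)$ & $O(\log^2 n)$\\
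\cite{R08} & undirected connectivity & $\poly(n)$ & $O(\log n)$\\ \hline
{\bf This paper} & $(1+\eps)$-approximate undirected distance & $\poly(n)$ & $\polylog(n)$\\ \hline
\end{tabular}
\caption{Deterministic algorithms, for polynomially bounded weights and fixed $\eps$.}\label{table:comp}
\end{table}

\subsection{Technical Overview}

Our starting point is the hopset construction of Elkin and Neiman \cite{EN17}. A hopset \cite{C00} is a set of extra edges with which all distances are approximated by paths of few hops. The hopsets of \cite{EN17} are based on the Thorup--Zwick hierarchy \cite{TZ06}. They are built scale by scale, and, in order to save memory, on a virtual graph that is never stored. One of the difficulties addressed in \cite{EN17} is the accumulation of stretch: with $\log n$ scales, each scale must have accuracy $\eps/\log n$.

In our model no intermediate graph can be stored, so each one is recomputed on demand, and the costs of successive scales multiply. A polylogarithmic overhead per scale then already gives time $n^{\Theta(\log\log n)}$, while a constant error per scale gives polynomial stretch. The remedy of \cite{EN17}, which is to iterate the construction on its own output, does not help here, as the first iteration is already too slow. We instead let the graphs {\em change slowly}. An old version of a graph is far cheaper to evaluate than the current one, and it is still similar enough to guide the computation.

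{\bf Tracking.} Consider a layered graph on $2^A$ vertices, whose weights decrease by at most one per time step. Suppose that reading a weight at time $\tau$ costs $4^\tau$. We show how to follow the $s$-$t$ distance at the same cost, apart from a start-up term, with error $O(A)$ per layer. Savitch's recursion would lose an additional logarithmic factor. We compute exact distances for old weights, and use them to select portals and to confine the search between consecutive portals. If there are many nearly shortest detours then few portals suffice, and if there are few then the search is narrow. At a suitable scale the two savings cancel the cost of splitting the problem, up to a factor of $1+o(1)$.

{\bf Boosting.} Given a constant-factor approximation of all distances, we let the estimates descend slowly towards the truth and follow them by a composition of trackers. After $O(\log n)$ time steps we have a $(1+\eps)$-approximation.

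{\bf Bootstrapping.} To obtain a constant-factor approximation, we repeatedly replace the graph by an emulator on fewer vertices. A long step of the hierarchy is computed by boosting, with short steps supplying the initial approximation. Waiting for each long step to complete would again cost superpolynomial time. So the short steps run ahead, and the result of a long step is blended into their input gradually.

Several ingredients come from earlier work. Our emulator is a locally computable variant of the subemulator of Andoni, Stein and Zhong \cite{ASZ20}. Running steps of all lengths concurrently is inspired by the spanning tree algorithm of Chong, Han and Lam \cite{CHL01}. Shifted portals and telescoping ball volumes are familiar from \cite{A98} and \cite{FRT04}, and rounding of weights from \cite{KS97}. Finding and storing hash functions one at a time follows \cite{N94}. Guiding an expensive computation by a cheap earlier one is in the spirit of the parareal method \cite{LMT01}.

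\subsection{Organization}

Section~\ref{sec:model} fixes the model. Tracking is the subject of Section~\ref{sec:track}, and boosting of Section~\ref{sec:boost}. Section~\ref{sec:emul} constructs local hopsets and emulators, and Section~\ref{sec:hier} assembles them into the final algorithm.

\section{The Model}\label{sec:model}

Logarithms are in base 2, $z^+=\max\{z,0\}$, and $n$ is sufficiently large. A {\em word} has $\polylog(n)$ bits. A {\em step} is either a query to the input of the current procedure, or an operation that takes $\polylog(n)$ time and space. The input of a procedure is usually provided by another procedure, which is run anew for every query. We need two standard tools.

\begin{lemma}\label{lem:hit}
Let $\Omega$ be a set of $O(b)$-bit names, with weights $\mu(v)\in[2^{-O(b)},1]$ that are powers of 2. Given membership queries to $2^{O(b)}$ subsets of $\Omega$, each of weight at least $p$, one can find a set of size $O(b\cdot\mu(\Omega)/p)$ that meets all of them, using $2^{O(b)}$ steps and $O(b)$ words. The set is described by $O(b^2)$ bits, from which membership of $v\in\Omega$ is decided in $\poly(b)$ time, given $\mu(v)$.
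\end{lemma}
\begin{proof}
Round $p$ down to a power of 2. Sample every $v$ with probability $\min\{1,8\mu(v)/p\}$, pairwise independently, from a seed of $O(b)$ bits. By Chebyshev's inequality each subset is missed with probability at most $1/8$. By Markov's inequality, some seed gives a sample of size at most $16\mu(\Omega)/p$ that meets at least half of the subsets not met so far. Find it by exhaustive search, store it, and repeat $O(b)$ times.
\end{proof}

\begin{lemma}[\cite{R08}]\label{lem:explore}
Suppose that an undirected graph is given by adjacency queries, and that the component of a vertex $x$ has at most $M$ vertices, of degree at most $M\le\poly(n)$. Then this component can be listed in $\poly(M)$ steps and $\polylog(n)$ space.
\end{lemma}
Indeed, \cite{R08} constructs in logarithmic space a universal exploration sequence for connected regular graphs of any given size and degree. We pad the degrees by self-loops, try every size up to $M$, and remove repetitions by rerunning the walk.

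\section{Tracking Distances under Slowly Changing Weights}\label{sec:track}

A {\em process of rate $\rho$}, for a positive integer $\rho$, is a sequence of integers $x(0),x(1),\dots$ with $0\le x(\tau)-x(\tau+1)\le\rho$. The constant sequence $\infty$ also counts as a process. We use two operations on processes.

{\em Subdivision.} A process $y$ of rate $\rho\ell$ is the sum of the $\ell$ processes $\lfloor (y+i)/\ell\rfloor$, $0\le i<\ell$, each of rate $\rho$. So it can be spread over a path of $\ell$ edges.

{\em Clipping.} Given a sequence $z$, let $y(0)=z(0)$, and let $y(\tau)$ be the median of $y(\tau-1)-\rho$, $z(\tau)$ and $y(\tau-1)$. Then $y$ is a process of rate $\rho$. By induction on $\tau$, it obeys every non-increasing lower bound on $z$, and every upper bound on $z$ that decreases by at most $\rho$ per step.

For $1\le T\le A\le\polylog(n)$, a {\em $(T,A)$-instance} is a directed graph with layers $0,\dots,L$, where $L\le 2^T$. The first layer is $\{s\}$ and the last is $\{t\}$. Every pair of vertices in consecutive layers carries a process of rate $\rho$. Every inner vertex $v$ has an integer {\em code length} $a(v)\in[0,A]$, and the weights $\mu(v)=2^{-a(v)}$ sum to at most 1. For a path $P$, let $x_\tau(P)$ be its weight at time $\tau$, and $a(P)$ the total code length of its inner vertices. An algorithm may query the value of a process at a given time. It may also query the {\em description}, which lists the vertices with their layers and code lengths.

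A {\em tracker} computes a process $y$ of rate $\rho L$, such that $y(\tau)$ is at least the $s$-$t$ distance at time $\tau$. It has {\em cost $(\gamma,S)$} if computing $y(\tau)$ takes at most $2^{\gamma\tau+S}$ steps and $S$ words, queries no time after $\tau$, and has {\em load} at most 1. Here a query to time $\tau'>0$ contributes $2^{-\gamma(\tau-\tau')}$ to the load. Queries to time 0 and to the description contribute nothing. Cost $(\gamma,S)$ implies cost $(\gamma',S)$ for all $\gamma'\ge\gamma$.

Costs compose. Suppose that the process queries of a procedure of cost $(\gamma,S_1)$ are answered by procedures of cost $(\gamma,S_2)$. Suppose also that its description queries are answered in $2^{S_2}$ steps and $S_2$ words, using only time 0 and the description. The combined load is at most 1, and the number of steps is at most $2^{\gamma\tau+S_1}(1+2^{S_2})+2^{\gamma\tau+S_2}$. So the combination has cost $(\gamma,S_1+S_2+2)$.

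\begin{theorem}\label{thm:track}
There is a constant $C$ such that, with $\gamma_T=2-1/T$ and $E_T=C(2-T^{-1/3})$, the $(T,A)$-instances have a tracker of cost $(\gamma_T,CT^{20}A)$ that satisfies, for every $\tau$ and every $s$-$t$ path $P$,
\[
y(\tau)\le x_\tau(P)+E_T\cdot\rho\cdot(a(P)+TL)~.
\]
\end{theorem}

The proof is by induction on $T$. We write it for $\rho=1$; in general, all slacks and errors are multiplied by $\rho$. We first fix a large absolute constant $T_0$, and then let $C$ be a large multiple of $2^{T_0}$. In this section the constants in $O(\cdot)$ depend on neither of them.

For $T\le T_0$, let $y(\tau)=\min_P x_{(\tau-a(P)-T)^+}(P)$. Since $\sum_P2^{-a(P)}\le1$ and $L\le2^T$, the load is at most 1. The error is at most $L(a(P)+T)$, and there are at most $2^{LA}$ paths. So the theorem holds by the choice of $C$.

From now on $T>T_0$. Set
\[
T'=\lfloor0.8T\rfloor,\qquad k=\lceil\sqrt T\rceil,\qquad K=2^k,\qquad \theta=K^{-3/4}~.
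\]

\subsection{Splitting an Instance}

We first obtain a bound with an additional term, proportional to the largest code length.

\begin{lemma}\label{lem:split}
Let $E'=(1+c/\sqrt T)E_{T'}$, for a suitable absolute constant $c$. The $(T,A)$-instances have a tracker of cost $(\gamma_T,\,4C(0.8T)^{20}A+O(TA))$ that satisfies $y(\tau)\le x_\tau(P)+E'\cdot(a(P)+TL+\theta AL)$ for all $\tau$ and $P$.
\end{lemma}
\begin{proof}
If $L\le2^{T'}$ we use the induction hypothesis, so assume $L>2^{T'}$. Let $S'=4C(0.8T)^{20}A+O(TA)$ be the bound obtained below, and let $M=\lceil4TS'\rceil$. Then $E'A\le M\le O(CT^{21}A)$.

Fix $\tau$ and let $\tau_0=(\tau-M)^+$. Denote by $\tilde x$ and $\tilde d$ the weights and distances at time $\tau_0$. Savitch's recursion computes $\tilde d$ exactly in $2^{O(TA)}$ steps and $O(T)$ words.

{\bf Construction.} Choose an integer $j\in[T/4,T/2]$, and put $\sigma=2^j$ and $r=\sigma/K$. Note that $\sigma\le L/K$. Choose also an offset $o\in[0,\sigma)$ that is a multiple of $\sigma/(2K^2)$. A {\em window} is an interval of layers $[i,i+r]\subseteq[1,L-1]$ with $i\equiv o\pmod\sigma$.

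For inner vertices $p,p',w$, consider the set
\begin{equation}\label{eq:family}
\{v~:~\tilde d(p,v)+\tilde d(v,p')\le\tilde d(p,w)+\tilde d(w,p')<\infty\}~.
\end{equation}
For $b=0,\dots,A$, Lemma~\ref{lem:hit} gives a set $X_b$ of $O(A2^b)$ vertices that meets all sets \eqref{eq:family} of weight at least $2^{-b}$. A {\em portal} is a vertex of some $X_b$ that lies in a window. It receives the new code length $b+\lceil2\log A\rceil+O(1)\le2A$, for the least such $b$. The constant is chosen so that the new weights sum to at most 1.

The {\em upper instance} has source $s$, sink $t$, and one layer for each window, consisting of the portals in it. Let $u,v$ lie in consecutive layers of this instance. If $\tilde d(u,v)=\infty$ then their process is $\infty$. Otherwise it is the output of the tracker for a {\em lower instance}, with source $u$, sink $v$, and inner vertices
\[
W(u,v)=\{w\ne u,v~:~\tilde d(u,w)+\tilde d(w,v)\le\tilde d(u,v)+3M\sigma\}~.
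\]
The lower instance has code lengths $a(w)-\lfloor-\log\mu(W(u,v))\rfloor$, and the original processes, shifted so that $\tau_0$ becomes time 0.

A lower instance has length at most $\sigma+r$, so it is a $(j+1,2A)$-instance. The upper instance has rate $\sigma+r$ and length at most $L/\sigma+2$, so it is a $(T-j+1,2A)$-instance. Both $j+1$ and $T-j+1$ are at most $T'$, so the induction hypothesis applies. Let $z_{j,o}(\tau)$ be the output of the upper tracker at its time $\tau-\tau_0$. It is at least the $s$-$t$ distance at time $\tau$. Finally, let $y$ be the clipping to rate $L$ of the sequence $\min_{j,o}z_{j,o}((\tau-3k)^+)$.

{\bf Cost.} The descriptions of the new instances are computed from $\tilde x$ in $2^{O(TA)}$ steps and $O(A)$ words. By composition, $z_{j,o}(\tau)$ has cost $(\gamma_{T'},S')$ with respect to the shifted processes. We now measure its load on the original processes, with exponent $\gamma_T\ge\gamma_{T'}+1/(4T)$. Queries to times after $\tau_0$ contribute at most 1. If $\tau_0>0$, queries to time $\tau_0$ contribute at most $2^{\gamma_{T'}M+S'-\gamma_TM}\le1$. There are at most $2TK^2$ choices of $(j,o)$, and clipping evaluates each earlier time once. Hence the load of $y(\tau)$ is at most $2\cdot2TK^2\cdot2\cdot2^{-3k}\le1$, and its cost is $(\gamma_T,S'+O(k))$.

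{\bf Error.} We may assume that $t$ is reachable. Let $P=(p_0,\dots,p_L)$ minimize $x_\tau(P)+E'a(P)$. By minimality, a subpath of $P$ with $\ell$ edges is within $E'A\ell\le M\ell$ of being shortest at time $\tau$. Since time $\tau_0$, each weight has decreased by at most $M$. Therefore
\begin{equation}\label{eq:near}
\tilde x(P[i,i'])\le\tilde d(p_i,p_{i'})+2M(i'-i)~.
\end{equation}
For $I=[i,i']\subseteq[1,L-1]$, let ${\cal L}(I)$ be the set of vertices lying on a $p_i$-$p_{i'}$ path of $\tilde x$-weight at most $\tilde x(P[i,i'])+2M(i'-i)$. It has the form \eqref{eq:family}. Let $f(I)=-\log\mu({\cal L}(I))$. Then $0\le f(I)\le a(p_h)$ for every $h\in I$.

Let ${\cal I}_j$ be the family of intervals in $[1,L-1]$ of length $2^j$ whose left end is a multiple of $2^j/(2K)$, and define
\[
f_j=\frac{2^j}{2K}\sum_{I\in{\cal I}_j}f(I)~.
\]
Charging each interval to its first $2^j/(2K)$ vertices shows that $0\le f_j\le a(P)$. As $j$ runs through $[T/4,T/2]$ in steps of $k+1$, the differences $f_{j-k}-f_{j+1}$ telescope. Fix $j$ for which this difference is at most $O(k/T)\cdot a(P)$.

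Call $I\in{\cal I}_{j+1}$ {\em active} if one of its first $r$ points is congruent to $o$ modulo $\sigma$. An active interval contains the window starting at that point and the next window. Different active intervals give different pairs of windows. For a uniformly random $o$, an interval of ${\cal I}_{j+1}$ is active with probability $1/K$, and an interval of ${\cal I}_{j-k}$ is a window with probability $1/(2K^2)$. So the left side of the following inequality has expectation $f_{j-k}-f_{j+1}$, and we can fix $o$ with
\begin{equation}\label{eq:cancel}
\sigma\sum_{J\text{ window}}f(J)-\sigma\sum_{I\text{ active}}f(I)\le O(k/T)\cdot a(P)~.
\end{equation}

For each window $J$, the set ${\cal L}(J)$ contains a portal of code length at most $f(J)+O(\log A)$. Reroute $P$ inside $J$ through this portal, along a path that witnesses its membership in ${\cal L}(J)$. Call the resulting path $P'$. Each rerouting adds at most $2Mr$ to the $\tilde x$-weight, $3Mr$ to the weight at time $\tau$, and $Ar$ to the code length. Thus
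\[
x_\tau(P')\le x_\tau(P)+O(ML/K),\qquad a(P')\le a(P)+O(AL/K)~.
\]

Let $u,v$ be consecutive among $s$, the chosen portals, and $t$. Let $[i,i']$ be the smallest interval containing their windows, where for $s$ and $t$ we use the layers $0$ and $L$. By \eqref{eq:near},
\[
\tilde x(P'[i,i'])-\tilde d(p_i,p_{i'})\le2M(\sigma+r)+4Mr\le3M\sigma~.
\]
The excess of a subpath is no larger, so the part of $P'$ from $u$ to $v$ is a path of their lower instance.

Now suppose that the two windows come from an active interval $I$. Every $w\in W(u,v)$ lies on a $p_i$-$p_{i'}$ path of weight at most $\tilde x(P'[i,i'])+3M\sigma\le\tilde x(P[i,i'])+4M\sigma$. As $I$ has length $2\sigma$, this gives $W(u,v)\subseteq{\cal L}(I)$. So each of the at least $\sigma-r-1$ vertices $w$ of $P'$ between $u$ and $v$ has code length at most $a(w)-f(I)+1$ in the lower instance. In every other lower instance the code lengths are at most the original ones.

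Apply the induction hypothesis to the parts of $P'$, and to its sequence of portals. The lower trackers together, and the upper tracker, have errors at most $E_{T'}$ times, respectively,
\begin{align*}
&a(P)-\sigma\sum_{I\text{ active}}f(I)+(j+2)L+O(AL/K)~,\\
&\sigma\sum_{J\text{ window}}f(J)+O(L\log A)+(T-j+1)L+O(AL/K)~.
\end{align*}
By \eqref{eq:cancel} and the inequality $\log A\le k+A/K$,
\[
z_{j,o}(\tau)\le x_\tau(P)+E_{T'}\big[(1+O(k/T))(a(P)+TL)+O(AL/K)\big]+O(ML/K)~.
\]
Recall that $E_{T'}\ge C$ and $M\le O(CT^{21}A)$. For large $c$ and $T_0$, the right side is therefore at most $U(\tau)-3kL$, where $U(\tau)=\min_P\{x_\tau(P)+E'(a(P)+TL+\theta AL)\}$. The function $U$ decreases by at most $L$ per step. So it bounds the delayed sequence, and hence also its clipping $y$.
\end{proof}

\subsection{Removing the Dependence on the Largest Code Length}

We complete the proof of Theorem~\ref{thm:track} by treating code lengths of different magnitudes separately. Let $h=\lceil k/4\rceil$, and choose an integer $g\in[h,2h)$. Define thresholds $A_i=T\cdot2^{g+ih}$ for $i=0,1,\dots$, up to the first one that is at least $A$.

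For vertices $u,v$, with $u$ in an earlier layer, we define a process $y_i(u,v)$ by downward induction on $i$. Form an instance with source $u$ and sink $v$. It contains the vertices $w$ of the intermediate layers that have $a(w)\le A_i$, with code lengths $a(w)+1$ and with their original processes. If $i$ is not the last index, then every two of these vertices $u',v'$ (including $u,v$) that are at least two layers apart are also joined by a new path, over which we subdivide $y_{i+1}(u',v')$. There are at most $2^{4A_i-1}$ new vertices, and they get code length $4A_i$. Let $y_i(u,v)$ be the output of Lemma~\ref{lem:split} on this instance, with $4\min\{A_i,A\}$ in place of $A$. It is at least the $u$-$v$ distance.

Our tracker outputs the minimum over $g$ of $y_0(s,t)$, delayed by $\lceil\log h\rceil$ time steps. It has rate $L$ and load at most 1. Since $\sum_i4\min\{A_i,A\}\le12A$, composition bounds the second component of its cost by $48C(0.8T)^{20}A+O(TA)\le CT^{20}A$.

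Fix a path $P$. Represent it in instance 0 by replacing every maximal run of vertices of code length above $A_0$ with a new path. Represent each run in instance 1 in the same way, and so on. For an inner vertex $v$, let $i(v)$ be the least $i$ with $a(v)\le A_i$. Let $\bar a(v)=A_{i(v)-1}$, or $\bar a(v)=0$ if $i(v)=0$. The position of $v$ has code length $4A_i$ in every instance $i<i(v)$, and $a(v)+1$ in instance $i(v)$.

In an instance $i\ge1$, the additive term $T+4\theta A_i$ of Lemma~\ref{lem:split} is $O(A_{i-1})$ per edge. We charge it to the inner vertices of the run, whose number is at least half the number of edges. Altogether $v$ is charged $a(v)+1+O(\bar a(v))$. In instance 0 the additive term is at most $T+1$ per edge, because $4\theta A_0\le1$.

For different $g$, the nonzero values of $\bar a(v)$ are distinct numbers of the form $T\cdot2^i$ below $a(v)$. So the average of $\bar a(v)$ over $g$ is at most $2a(v)/h$. For some $g$, the total error is thus at most
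\[
E'\big[(1+O(1/h))a(P)+(T+2)L\big]+L\lceil\log h\rceil\le(1+O(T^{-1/2}))E_{T'}\cdot(a(P)+TL)~.
\]
As $E_T-E_{T'}=\Omega(CT^{-1/3})$ and $T>T_0$, Theorem~\ref{thm:track} follows. \qed

\section{From Constant Stretch to Stretch $1+\eps$}\label{sec:boost}

An {\em $\alpha$-oracle} for a distance function $d$ is a procedure that computes an integer $D(x,y)$ with $d(x,y)\le D(x,y)\le\alpha d(x,y)$. We may assume that $D$ is symmetric. Fix an integer $\alpha\ge2$ and $0<\eps<1$. We are given a connected undirected graph on $N\le\poly(n)$ vertices with positive integer weights $w$, and an $\alpha$-oracle for it. We want to approximate $d(s,t)$, for $s\neq t$. Unless stated otherwise, constants in this section may depend on $\alpha$ and $\eps$.

We first reduce to the unweighted case. Let $\delta=\eps D(s,t)/(\alpha N)$. Keep only the vertices $x$ with $D(s,x)\le\alpha D(s,t)$, and join every two of them by an edge of weight $w'=\lceil\min\{w,D\}/\delta\rceil=O(N)$. The new distances satisfy $d(s,t)\le\delta d'(s,t)\le(1+\eps)d(s,t)$. For distinct vertices we have $d'\ge\max\{1,d/\delta\}$, so $w'$ is an $(\alpha+1)$-oracle for $d'$. Subdivide the edges into unit edges. The oracle extends to the new vertices by minimizing over the endpoints of their edges, and over the direct route when they share an edge. After renaming $N$ and $\alpha$, the graph is unweighted.

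\paragraph{Blocks of scales.}
Let $\nu=\lceil\log N\rceil$. Let $T$ range over the powers of 2 with $T^{21}\le\nu$, and let $T^*$ be the largest of them. For a small constant $\eta\le1/40$, itself a power of 2, set
\[
A_T=\nu/T^{20},\qquad\eta_T=\eta/T^{20}~.
\]
Note that $A_T\ge\nu^{1/21}\ge T$ and $A_{T^*}\le2^{21}T^*$. Let $j^*$ be the least multiple of $T^*$ that is at least $\nu$.

A {\em block} is an interval $I=(j-T,j]\subseteq(0,j^*]$ such that $T$ divides $j$. Let $\up(I)$ be its upper half. Let $\nxt(I)$ be the longest block with upper end $j-T$, or $\bot$ if $j=T$. A vertex $x$ is {\em bad} for $I$ if
\[
|\Ball(x,6\alpha2^j)|>2^{A_T}\cdot|\Ball(x,\eta_T2^{j-T}/\alpha)|~.
\]
No vertex is bad when $T=1$.

Walks may pause at a vertex, and a pause counts as an edge. For an edge $e$ define $\phi_e(\bot)=0$. Let $\phi_e(I)=A_T+\phi_e(\up(I))$ if an endpoint of $e$ is bad for $I$, and $\phi_e(I)=A_T+\phi_e(\nxt(I))$ otherwise. The sequence of blocks visited from $I$ always passes through $\nxt(I)$. So in both cases $\phi_e(I)\ge A_T+\phi_e(\nxt(I))$.

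\begin{claim}\label{claim:phi}
$\phi_e(I)\le C_1\nu$, where $C_1$ is an absolute constant times $\log(\alpha/\eta)$.
\end{claim}
\begin{proof}
In this proof constants are absolute. The sequence $I,\nxt(I),\nxt(\nxt(I)),\dots$ has $O(\nu/T^*)$ blocks of length $T^*$, and at most two of any other length. They contribute $O(\nu)$. Every other visited block is a half of a block for which an endpoint of $e$ is bad. It thus suffices to bound the sum of $A_T$ over the blocks for which a fixed vertex $x$ is bad.

Extend each such block to the interval between the logarithms of the two radii in the definition. The extension has length at most $\Gamma T$, where $\Gamma=O(\log(\alpha/\eta))$, and $\log|\Ball(x,2^z)|$ grows by more than $A_T$ as $z$ crosses it. Scan the blocks by increasing length, and select a block if its extension is disjoint from those of the blocks selected before. The selected blocks contribute at most $\nu$. Charge any other block to a selected block, no longer than itself, whose extension meets its own. A selected block is charged by $O(\Gamma)$ blocks of each length, and $A_T$ decreases geometrically. So the total is $O(\Gamma\nu)$.
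\end{proof}

Fix $\eta$ so small that $120\alpha C_1\eta\le\eps$. For a constant $E\ge1$ to be determined, let $Y=\lceil EC_1\nu/\eps\rceil$.

\paragraph{Construction.}
For a block $I=(j-T,j]$, vertices $u,v$, and an integer $1\le\ell\le2^j\prod_{T'>T}(1+15\eta_{T'})$, we define a process $F_I(u,v,\ell)$. It has rate $\ell$, starts at $Y\cdot D(u,v)$, and never drops below $Y\cdot d(u,v)$. Note that $\ell\le2^{j+1}$. At the bottom, $F_\bot(u,v,1)$ equals $\max\{Y\cdot D(u,v)-\tau,Y\}$ if $u,v$ are adjacent, and is constant otherwise.

Let $\sigma=2^{j-T}$. If $\ell\le\sigma$, set $F_I(u,v,\ell)=F_{\nxt(I)}(u,v,\ell)$. Otherwise, let $\Omega=\{z:D(u,z)\le4\alpha2^j\}$. Consider those sets $\{z:D(x,z)\le\eta_T\sigma\}$ that are contained in $\Omega$ and have size at least $|\Omega|/2^{A_T}$. Lemma~\ref{lem:hit} gives a set $X$ of $O(\nu2^{A_T})$ vertices that meets all of them. In particular, if $d(u,x)\le2^{j+1}$ and $x$ is not bad for $I$, then $x$ is within distance $\eta_T\sigma$ of $X$.

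Let $g=\max\{1,\eta_T\sigma\}$ and $L=\lfloor(1+15\eta_T)\ell/g\rfloor$. Form an instance of rate $g$, with source $(u,0)$, sink $(v,L)$, and vertices $(z,p)$ for $z\in X\cup\{u,v\}$ and $0<p<L$. For $p<p'$ let $\ell'=(p'-p)g$, and join $(z,p)$ to $(z',p')$ by a path of $p'-p$ edges. Over this path subdivide $F_{\nxt(I)}(z,z',\ell')$ if $\ell'\le\sigma$, and $F_{\up(I)}(z,z',\ell')$ if $\ell'>\sigma$. For $T=1$, paths of the second kind are omitted.

With uniform code lengths this is an $(O(T),O(A_T))$-instance. By Theorem~\ref{thm:track}, it has a tracker $y$ of cost $(2,O(T^{20}A_T))=(2,O(\nu))$ and error at most $C_2\ell A_T$, where $C_2$ does not depend on $E$. Set $E=2C_2+2$. Let $F_I(u,v,\ell)$ be the clipping to rate $\ell$ of the sequence $Y\cdot D(u,v),y(0),y(1),\dots$. The lower bound $Y\cdot d(u,v)$ follows from the triangle inequality.

\begin{lemma}\label{lem:walk}
Let $b(\tau)=\max\{\alpha Y-\tau,Y\}$. If $\Pi$ is a $u$-$v$ walk of length $\ell$, then the value of $F_I(u,v,\ell)$ at time $\tau$ is at most $\ell\cdot b(\tau)+E\sum_{e\in\Pi}\phi_e(I)$.
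\end{lemma}
\begin{proof}
We use induction along the definition. The cases $I=\bot$ and $\ell\le\sigma$ are immediate. The bound holds at time 0 and decreases by at most $\ell$ per step. So it suffices to prove it for $y(\tau-1)$.

Mark the two ends of $\Pi$, and every position whose vertex is not bad for $I$. Cut $\Pi$ into pieces greedily: from the current mark go to the farthest later mark within $\sigma/2$ steps, or to the next mark if there is none. Two consecutive pieces have total length above $\sigma/2$, so there are at most $5\ell/\sigma$ pieces.

At each inner cutting point, insert a trip to a vertex of $X$ at distance at most $\eta_T\sigma$ and back, and move the cut to that vertex. Pad each piece with pauses to a multiple of $g$. Each piece grows by at most $3\eta_T\sigma$, so at most $15\eta_T\ell$ edges are inserted. The pieces now define a path in the instance. It is completed to the sink by edges from $(v,p)$ to $(v,p+1)$, whose processes are identically 0.

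A piece whose original length is at most $\max\{1,\sigma/2\}$ still has length at most $\sigma$. Hence, if a piece is passed to $\up(I)$, then each of its original edges has a bad endpoint. (In particular, this does not happen for $T=1$.) Apply the induction hypothesis to all pieces. An original edge $e$ contributes at most $\phi_e(I)-A_T$ to the sums, and an inserted edge at most $C_1\nu$. So $y(\tau-1)$ exceeds the claimed bound by at most
\[
\ell\cdot\big[1+15\eta_T(\alpha Y+EC_1\nu)+C_2A_T-EA_T\big]~.
\]
The second term in the brackets is at most $60\alpha C_1\eta\cdot EA_T/\eps\le EA_T/2$. By the choice of $E$, the whole expression is not positive.
\end{proof}

We output the minimum over $\ell\le N$ of $F_I(s,t,\ell)/Y$ at time $\alpha Y$, for $I=(j^*-T^*,j^*]$. By Lemma~\ref{lem:walk} and Claim~\ref{claim:phi}, it lies between $d(s,t)$ and $(1+\eps)d(s,t)$.

A call at time 0 is a single oracle query. A call at time $\tau>0$ takes $4^\tau N^{O(1)}$ steps, including its calls at time 0 and the recomputations of $X$. Its recursive calls at positive times $\tau'$ satisfy $\sum4^{\tau'}\le4^\tau$. The recursion has depth $O(\nu)$, and $\alpha Y=O(\nu)$. Rescaling $\eps$, and rounding the final answer down to an integer, we obtain the following.

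\begin{theorem}\label{thm:boost}
Fix $\alpha$ and $\eps>0$. Given an $N$-vertex connected undirected graph with positive integer weights and an $\alpha$-oracle for it, a $(1+\eps)$-oracle can be implemented with $N^{O(1)}$ steps per query and $\polylog(n)$ space.
\end{theorem}

\section{Local Hopsets and Emulators}\label{sec:emul}

From now on a {\em graph} $H$ is connected and undirected, with positive integer weights. It has a vertex set $V(H)\subseteq[n]$, membership in which is tested in one step, and an additional {\em sink} $\star$. It is accessed through the adjacency lists of the vertices of $V(H)$. Degree bounds do not apply to the sink, and balls do not include it.

For $U\subseteq V(H)$, let $d_{H/U}$ be the distance after merging $U$ into the sink:
\[
d_{H/U}(x,y)=\min\{d_H(x,y),~d_H(x,U\cup\{\star\})+d_H(y,U\cup\{\star\})\}~.
\]
We say that $U$ is {\em $(M,\alpha)$-dense} in $H$ if $|\Ball_H(x,r)|\ge M$ implies $d_H(x,U\cup\{\star\})\le\alpha r$, for all $x$ and $r$.

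The next lemma replaces $H$ by an emulator on a dense set. The quality $\alpha$ of the given oracle affects the running time, but not the stretch.

\begin{lemma}\label{lem:emul}
Fix $\alpha\ge2$, and let $m\le M\le\poly(n)$. Suppose we are given a graph $H$ of degree at most $M$, an $(M,\alpha)$-dense set $X$, and an $\alpha$-oracle $D$ for $d_{H/X}$. Then the following can be accessed with $(M\log n)^{O(1)}$ steps per query and $\polylog(n)$ space.
\begin{enumerate}
\item A graph $H'$ on $X$ of degree at most $m$, called the {\em emulator}, and at most $n$ {\em witness sets}, each consisting of $m$ vertices of $H$. We have $d_{H'}\le34d_H$ on $X\cup\{\star\}$. Every edge $(u,v)$ of $H'$, of weight $w$, either satisfies $w\ge d_H(u,v)$, or has $v=\star$ and a witness set inside $\Ball_H(u,2w)$.
\item An {\em extension} $\hat\Phi$, to pairs in $V(H)\cup\{\star\}$, of any given function $\Phi$ on pairs in $X\cup\{\star\}$. If $U\subseteq X$ and $\Phi\le c\cdot d_{H/U}$, then $\hat\Phi\le(16c+15)d_{H/U}$. If $d'\le d_H$ is a pseudometric and $\Phi\ge d'$, then $\hat\Phi\ge d'$.
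\end{enumerate}
In particular, the extension of $\Phi=0$ is a $15$-oracle for $d_{H/X}$.
\end{lemma}
\begin{proof}
Let $R(x)=d_H(x,X\cup\{\star\})$ and $r(x)=D(x,\star)\in[R(x),\alpha R(x)]$.

{\bf The hopset.} For $x$ with $R(x)>0$, let $B(x)$ be the component of $x$ in the subgraph induced by $\{y:D(x,y)\le r(x)/(2\alpha^2)\}$. Since $d_{H/X}(x,y)=d_H(x,y)$ whenever the former is below $R(x)$,
\[
\Ball_H(x,R(x)/(2\alpha^3))\subseteq B(x)\subseteq\Ball_H(x,R(x)/(2\alpha))~.
\]
By density $|B(x)|<M$, so Lemma~\ref{lem:explore} lists $B(x)$.

On pairs in $B(x)$ we have $d_{H/X}=d_H$. Give each such pair the smaller of its weight in $H$ and its $D$-value. The distances in this complete graph lie between $d_H$ and $D$, so $D$ is an $\alpha$-oracle for it. From $x$ to the vertices of the smaller ball above, they equal $d_H$. Approximate the distances from $x$ within a factor of 2 by Theorem~\ref{thm:boost}.

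Whenever $y\in B(x)$ and $x\in B(y)$, add a hopset edge $(x,y)$, whose weight is the smaller of the two estimates. This weight is at least $d_H(x,y)$. If $0<d_H(x,y)\le R(x)/(4\alpha^3)$, then the edge exists and has weight at most $2d_H(x,y)$.

Let $J(x,y)$ be the least weight of an $x$-$y$ walk with at most $\beta=O(\alpha^5)$ edges of $H$ and of the hopset, that does not have $\star$ as an inner vertex. Then $J$ is symmetric and $J\ge d_H$. For $x\ne\star$, all finite values $J(x,\cdot)$ can be listed in $M^{O(1)}$ steps. Let $\zeta=1/(4\alpha^2)$. We claim the following.
\begin{quote}
$(*)$ If all vertices of a shortest $x$-$y$ path, except possibly $y$, are within distance $(1-\zeta)R(x)$ of $x$, then $J(x,y)\le2d_H(x,y)$.
\end{quote}
If $R(x)=0$, the path has at most one edge. Otherwise each of these vertices $z$ has $R(z)\ge\zeta R(x)$. Follow the path by alternating between a longest hop of true length at most $\zeta R(x)/(4\alpha^3)$ and a single edge of $H$. Each such pair advances by more than $\zeta R(x)/(4\alpha^3)$, so $O(\alpha^5)$ edges suffice.

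{\bf Pivots.} If $R(x)>0$, let the {\em parent} $p(x)$ minimize $J(x,y)$ among the vertices $y$ with $r(y)\le r(x)/(4\alpha)$. On a shortest path from $x$ to $X\cup\{\star\}$, the first vertex beyond distance $(1-\zeta)R(x)$ is a candidate. So $(*)$ gives $J(x,p(x))\le2R(x)$. Also, $R(p(x))\le R(x)/4$.

Following parents therefore leads, in $\polylog(n)$ moves, to a {\em pivot} $\pi(x)\in X\cup\{\star\}$. The sum $\lambda(x)$ of the $J$-values along the way satisfies $d_H(x,\pi(x))\le\lambda(x)\le3R(x)$. If $R(x)=0$ then $\pi(x)=x$ and $\lambda(x)=0$.

{\bf The extension.} Define
\[
\hat\Phi(x,y)=\min\{J(x,y),~\lambda(x)+\Phi(\pi(x),\pi(y))+\lambda(y)\}~.
\]
The lower bound follows from the triangle inequality. For the upper bound let $\delta=d_{H/U}(x,y)$. If $\delta<R(x)/2$, then $\delta=d_H(x,y)$ and $(*)$ applies. Otherwise $R(x)\le2\delta$ and $R(y)\le3\delta$. Then $\lambda(x)+\lambda(y)\le15\delta$ and $d_{H/U}(\pi(x),\pi(y))\le16\delta$, as required.

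{\bf The emulator.} First define a graph $H^*$ on $X$. For every finite $J(x,y)$ with $\pi(x)\ne\pi(y)$, it has an edge $(\pi(x),\pi(y))$ of weight $\lambda(x)+J(x,y)+\lambda(y)$. Among parallel edges we keep the lightest. Clearly $d_{H^*}\ge d_H$.

Conversely, take a shortest path in $H$ between two vertices of $X\cup\{\star\}$. By splitting it at the sink, we may assume that $\star$ appears only as its last vertex, if at all. From the current vertex $x$, move to the first vertex $y$ of the path with $\ell=d_H(x,y)>R(x)/2$. Then $R(x)\le2\ell$ and $R(y)\le3\ell$, and $J(x,y)\le2\ell$ by $(*)$. So the two pivots coincide, or are joined by an edge of weight at most $17\ell$. Hence $d_{H^*}\le17d_H$.

It remains to bound the degrees. For $u\in X$, let $\cut(u)$ be the least $z$ for which one of the following holds (and $\infty$ if there is none):
\begin{itemize}
\item there are $m$ vertices $x$ with $\pi(x)=u$ and $\lambda(x)\le z$;
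\item there are $m$ vertices of $X$ joined to $u$ in $H^*$ by edges of weight at most $z$.
\end{itemize}
These $m$ vertices form the witness set of $u$. They lie in $\Ball_H(u,\cut(u))$.

The vertices with $\pi(x)=u$ and $\lambda(x)\le z$ form a subtree of the parent forest, rooted at $u$. The children of $y$ are among the vertices with finite $J(y,\cdot)$. So we can traverse this subtree without a stack, stopping after $m$ vertices. If it has fewer, we obtain from it all edges of $H^*$ at $u$ of weight at most $z$. Binary search thus finds $\cut(u)$, the witness set, and all edges at $u$ lighter than $\cut(u)$.

To get $H'$, delete every edge between $u,v\in X$ of weight at least $\min\{\cut(u),\cut(v)\}$. Join $u$ to the sink by an edge whose weight is the least of three numbers: $\cut(u)$, the weight of the lightest deleted edge at $u$, and the weight of $(u,\star)$ in $H^*$. (Omit this edge if all three are infinite.)

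The degrees are now at most $m$, and adjacency lists are computable as above. A deleted edge of weight $w$ is replaced by a path through the sink of weight at most $2w$, so $d_{H'}\le34d_H$. Finally, if $(u,\star)$ received a new weight $w$, then $\cut(v)\le w$ for some $v$ with $d_H(u,v)\le w$. The witness set of $v$ lies in $\Ball_H(u,2w)$.
\end{proof}

\section{The Hierarchy}\label{sec:hier}

Let $Q=\lceil\log n\rceil$ and $B=2^{21}$. Let $\kappa\ge8$ be a power of 2 with $Q^\kappa\le\poly(n)$. A {\em $\kappa$-net} of a graph $F$ is a $(Q^{2\kappa},B)$-dense set of at most $|V(F)|/(8Q^\kappa)$ vertices. All vertex sets in this section are stored as Boolean circuits that take the name of a vertex and make no graph queries. We verify in Section~\ref{sec:nets} that these circuits have size $\polylog(n)$.

We first use nets to build an oracle. We then use the oracle to build a net with twice the parameter.

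\subsection{From Nets to an Oracle}

\begin{lemma}\label{lem:run}
Let $F$ have degree at most $Q^{3\kappa}$. One can construct a $(Q^{2\kappa},B)$-dense set $U$ of at most $|V(F)|/(4Q^\kappa)$ vertices, and a $15$-oracle for $d_{F/U}$ that takes $Q^{O(\kappa)}$ steps per query and $\polylog(n)$ space. For each power of two $8\le\kappa'\le\kappa$, the construction computes and stores $O(\kappa/\kappa')$ many $\kappa'$-nets. These are nets of graphs of degree at most $Q^{65\kappa'}$, which are accessible in $Q^{O(\kappa)}$ steps and $\polylog(n)$ space.
\end{lemma}

\paragraph{Construction.}
Let $\Delta_i=32^i$, and let $I$ be the largest index with $8\Delta_I\le\kappa$. Let $K=2B$. We define sets $V_0\supseteq V_1\supseteq\dots\supseteq V_\kappa$, where $V_t=V(F)$ for all $t\le0$. For $0\le i\le I$ and $-1\le a\le\kappa/\Delta_i$ we define a graph $H_{i,a}$. We denote by $H'_{i,a}$ its emulator from Lemma~\ref{lem:emul}, with
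\[
X=V_{a\Delta_i},\qquad m=m_i=Q^{512\Delta_i}~.
\]
The oracle required by that lemma is supplied below.

At the top, $H_{I,a}=F$ for all $a$. For $i<I$, write $a=32c+e$ with $0\le e<32$, and let
\begin{equation}\label{eq:blend}
H_{i,a}=\begin{cases}
H'_{i+1,c-1} & e\le16,\\
H'_{i,32c} & e=17,\\
K^{(e-21)^+}\cdot H'_{i,32c}~\cup~K^{(21-e)^+}\cdot H'_{i+1,c} & 18\le e\le24,\\
H'_{i+1,c} & e\ge25.
\end{cases}
\end{equation}
A coefficient multiplies all edge weights of a graph. Thus sequence $i$ first moves to an emulator of its own current graph, and then passes gradually to the emulator supplied by sequence $i+1$.

For $i<I$, the vertex set of $H_{i,a}$ is $V_\ell$, where the {\em level} $\ell$ is $(c-1)\Delta_{i+1}$ if $e\le16$, and $c\Delta_{i+1}$ otherwise. In both cases
\begin{equation}\label{eq:level}
\ell<a\Delta_i\qquad\text{and}\qquad(a+16)\Delta_i\le\ell+2\Delta_{i+1}~.
\end{equation}
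The degree of $H_{i,a}$ is at most $2m_{i+1}\le Q^{65\cdot8\Delta_{i+1}}$. We compute an $8\Delta_{i+1}$-net of it, and declare this net {\em reserved} at all $t$ with $\ell<t\le\ell+2\Delta_{i+1}$. For $H_{I,a}=F$ we compute a single $\kappa$-net, which is reserved at all $t$. In either case the net of $H_{i,a}$ is $(m_i,B)$-dense in it. For $t\ge1$, define $V_t$ as the union of the nets reserved at $t$.

The objects are built in the following order. We start with the emulators $H'_{i,-1}$ for $i=I,\dots,0$, the net of $F$, and the nets of the graphs of negative level. Then, for $t=0,\dots,\kappa$, the set $V_t$ is determined by nets computed earlier. We build the emulators with $a\Delta_i=t$, by increasing $i$. After that all graphs of level $t$ are defined, and we compute their nets. Only the nets are stored; a graph is merely a procedure.

A net reserved at $t+1$ is either reserved at $t$, or belongs to a graph of level $t$. So the sets are indeed nested. We claim that $|V_t|\le|V(F)|/(4Q^t)$ for $1\le t\le\kappa$. The net of $F$ accounts for at most half of this. For each $i<I$, at most 64 nets are reserved at $t$. By induction, each has size at most $|V(F)|\cdot Q^{-\ell-8\Delta_{i+1}}\le|V(F)|\cdot Q^{-t-6\Delta_{i+1}}$. Together they account for less than the other half.

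\paragraph{Consecutive graphs are close.}
Two graphs with nested vertex sets, both containing $U$, are {\em $K$-close modulo $U$} if their distances after merging $U$ into the sink agree within a factor of $K$ on their common vertices, including the sink.

\begin{claim}\label{claim:emul}
If $t\ge a\Delta_i$ and the net of $H_{i,a}$ is reserved at $t$, then $H_{i,a}$ and $H'_{i,a}$ are $K$-close modulo $V_t$. By \eqref{eq:level}, this applies whenever $a\Delta_i\le t\le(a+2)\Delta_i$.
\end{claim}
\begin{proof}
One direction holds because $34\le K$. For the other, consider an edge $(u,\star)$ of weight $w$ for which $\Ball_{H_{i,a}}(u,2w)$ contains a witness set. By density of the net, $u$ is within distance $2Bw=Kw$ of $V_t\cup\{\star\}$. Every other edge is at least as long as the distance between its ends.
\end{proof}

\begin{claim}\label{claim:slow}
If $a\ge0$ and $a\Delta_i\le t\le(a+1)\Delta_i$, then $H_{i,a-1}$ and $H_{i,a}$ are $K$-close modulo $V_t$.
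\end{claim}
\begin{proof}
We use downward induction on $i$; the case $i=I$ is trivial. All comparisons are modulo $V_t$. By \eqref{eq:blend}, the two graphs are equal unless $17\le e\le25$. In that case $c\Delta_{i+1}<t\le(c+1)\Delta_{i+1}$. Consider the sequence
\[
H'_{i,32c}~,\qquad H_{i,32c}=H'_{i+1,c-1}~,\qquad H_{i+1,c-1}~,\qquad H_{i+1,c}~,\qquad H'_{i+1,c}~.
\]
Every two consecutive graphs in it are $K$-close. For the third pair this is the induction hypothesis. For the other pairs it is Claim~\ref{claim:emul}; note that $H_{i,32c}$ has level $(c-1)\Delta_{i+1}$, so its net is reserved at $t$. The first pair settles the case $e=17$.

The two ends of the sequence have the same vertex set, and they are $K^4$-close. So adding to one of them a copy of the other, multiplied by $K^4$, changes no distance modulo $V_t$. Hence the third line of \eqref{eq:blend} gives the correct distances also for $e=17$ and $e=25$. When $e$ grows by one, each coefficient in that line changes by a factor of at most $K$.
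\end{proof}

The proof uses only emulators built before stage $t$, so we may apply the claim during that stage.

\paragraph{Supplying the oracles.}
Let $t=a\Delta_i$. To build $H'_{i,a}$ we need $V_t$ to be dense in $H=H_{i,a}$. This holds since $V_t$ contains the net of $H$. We also need an $\alpha$-oracle for $d_{H/V_t}$, with an absolute constant $\alpha$. If $a\le0$ then $d_{H/V_t}=0$, so assume $a\ge1$.

For $i=0$, run Dijkstra's algorithm from $x$ until it has settled a vertex of $V_t\cup\{\star\}$, or $m_0$ vertices. This takes $\polylog(n)$ steps and space. If $r(x)$ is the last distance settled, then $r(x)\le d_H(x,V_t\cup\{\star\})\le B\cdot r(x)$ by density. Return $B(r(x)+r(y))$, or $d_H(x,y)$ if $y$ was settled and this value is smaller. The answer is at least $\delta=d_{H/V_t}(x,y)$. If $\delta<r(x)$ it is exact. Otherwise $r(x)\le\delta$ and $r(y)\le(B+1)\delta$, so it is at most $B(B+2)\delta$.

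For $i\ge1$, note that $H_{i-1,32a}=H'_{i,a-1}$, and that its emulator on $V_t$ has just been built. So Lemma~\ref{lem:emul} provides a 15-oracle $\Phi$ for $H'_{i,a-1}$ modulo $V_t$. By Claim~\ref{claim:emul}, $K\Phi$ is a $15K^2$-oracle for $H_{i,a-1}$ modulo $V_t$, on the vertices of $H'_{i,a-1}$. Its extension is an $O(K^2)$-oracle on all vertices of $H_{i,a-1}$. By Claim~\ref{claim:slow}, multiplying it by $K$ gives an $O(K^4)$-oracle for $d_{H/V_t}$.

\paragraph{Running time.}
We apply Lemma~\ref{lem:emul} to $H_{i,a}$ with $M=Q^{O(\Delta_i)}$. Thus each procedure associated with the pair $(i,a)$ takes $Q^{O(\Delta_i)}$ steps, counting a call to another pair as one step. Give the pair $(i,a)$ the {\em rank} $(a+1/4)\Delta_i$.

For its oracle, $(i,a)$ calls $(i,a-1)$ and $(i-1,32a)$. For its input, it calls $(i+1,c-1)$ if $e\le16$, and $(i,32c)$ or $(i+1,c)$ if $e\ge17$. Each of these calls lowers the rank by at least $\Delta_i/8$. All ranks lie in $[-\kappa,2\kappa]$. So along any chain of calls the values $\Delta_i$ sum to $O(\kappa)$. It follows that a query takes $Q^{O(\kappa)}$ steps in total, with recursion depth $O(\kappa)$.

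Finally, take $U=V_\kappa$, which contains the net of $F$, and the 15-oracle of the pair $(I,\kappa/\Delta_I)$. This proves Lemma~\ref{lem:run}. \qed

\subsection{From an Oracle to Nets}\label{sec:nets}

\begin{lemma}\label{lem:net}
A $\kappa$-net of a graph $F$ of degree at most $Q^{65\kappa}$ can be computed in $Q^{O(\kappa)}\cdot n^{O(1)}$ steps and $\polylog(n)$ space. It is described by a circuit of size $\polylog(n)$.
\end{lemma}
\begin{proof}
For $\kappa=8$, run Dijkstra's algorithm from each vertex until it settles the sink or $Q^{16}$ other vertices. Apply Lemma~\ref{lem:hit} to the sets of $Q^{16}$ vertices obtained in this way.

We now construct a $2\kappa$-net, assuming the lemma for parameters up to $\kappa$. The construction has four stages.
\begin{enumerate}
\item Let $F_1$ be the emulator of $F$ with $X=V(F)$ and $m=Q^{3\kappa}$. The oracle needed here is identically zero.
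\item Apply Lemma~\ref{lem:run} to $F_1$, obtaining a set $U_1$ and an oracle. Use them to build an emulator $F_2$ of $F_1$ on $U_1$, again with $m=Q^{3\kappa}$.
\item Apply Lemma~\ref{lem:run} to $F_2$, obtaining a set $U_2$ and a 15-oracle $\Phi$ for $d_{F_2/U_2}$. Let $\hat\Phi$ be the extension of $\Phi$ to $V(F_1)=V(F)$.
\item By Lemma~\ref{lem:hit}, find a set $W$ that meets the witness sets of $F_1$ and of $F_2$. For each $x$, let it also meet a set of $Q^{3\kappa}$ vertices $y\in V(F)$ with the smallest values of $\hat\Phi(x,y)$, provided that there are that many vertices.
\end{enumerate}
Output $Z=U_2\cup W$. We have $|U_2|\le|V(F)|/(16Q^{2\kappa})$ and $|W|=O(|V(F)|\log n/Q^{3\kappa})$, so $Z$ is small enough.

Since $Z$ meets the witness sets of $F_1$, every edge $(u,v)$ of $F_1$ has weight at least $d_{F/Z}(u,v)/2$. Since it meets those of $F_2$, every edge $(u,v)$ of $F_2$ has weight at least $d_{F/Z}(u,v)/4$. As $U_2\subseteq Z$, we get $\Phi\ge d_{F/Z}/4$. On the other hand, $\Phi\le15\cdot34\,d_{F_1}$ and $d_{F_1}\le34d_F$. By the second item of Lemma~\ref{lem:emul},
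\[
d_{F/Z}/4~\le~\hat\Phi~\le~(16\cdot510+15)\cdot34\,d_F~\le~B\cdot d_F/4~.
\]
Suppose that $|\Ball_F(x,r)|\ge Q^{4\kappa}$. Then some $z\in W$ has $\hat\Phi(x,z)\le Br/4$, and so $d_F(x,Z\cup\{\star\})=d_{F/Z}(x,z)\le Br$. Thus $Z$ is a $2\kappa$-net, with the same constant $B$.

It remains to bound the resources. The construction computes $O(\kappa)$ nets with parameters at most $\kappa$, on graphs whose queries take $Q^{O(\kappa)}$ steps. So the number of steps satisfies $t(2\kappa)\le Q^{O(\kappa)}(t(\kappa)+n^{O(1)})$. The exponents form a geometric series, and hence $t(\kappa)\le Q^{O(\kappa)}n^{O(1)}$.

Let $s(\kappa)$ be the size of the circuit that describes a $\kappa$-net, given a gate for membership in $V(F)$. The circuits for the sets $V_t$ share their gates. Summing over powers of two,
\[
s(2\kappa)\le\sum_{\kappa'\le\kappa}O(\kappa/\kappa')\cdot s(\kappa')+\polylog(n)~,
\]
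which gives $s(\kappa)\le\kappa^{O(1)}\polylog(n)=\polylog(n)$. The constructions are nested to depth $O(\log\kappa)$, and each adds $\polylog(n)$ working space.

Finally, passing to an emulator multiplies the largest weight by $O(n)$. Every graph that arises is obtained from $F$ by $O(\log^2\kappa)$ rounds of emulators and of scalings by constants. So all weights have $\polylog(n)$ bits.
\end{proof}

\subsection{The Algorithm}

Let $G$ have positive integer weights bounded by $w_{\max}\le\poly(n)$. We test whether $s$ and $t$ are connected using \cite{R08}. Then we join every vertex to a sink by an edge of weight $n\cdot w_{\max}$. This changes no finite distance of $G$. Call the resulting graph $F$.

Let $\kappa\ge8$ be the least power of 2 with $Q^\kappa>n$. Then $Q^{O(\kappa)}=\poly(n)$, and $F$ has degree at most $Q^{3\kappa}$. Apply Lemma~\ref{lem:run}, computing the nets by Lemma~\ref{lem:net}. The set $U$ has size less than 1, so it is empty, and we have a 15-oracle for $d_F$. Theorem~\ref{thm:boost} turns it into a $(1+\eps)$-oracle. This proves our main result.

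\begin{theorem}\label{thm:main}
For every fixed $\eps>0$, there is a deterministic algorithm that runs in polynomial time and $\polylog(n)$ space with the following guarantee. Given an undirected $n$-vertex graph $G$ with polynomially bounded positive integer weights, and vertices $s,t$, it outputs a number $\hat d$ such that
\[
d_G(s,t)\le\hat d\le(1+\eps)\cdot d_G(s,t)~.
\]
\end{theorem}

\begin{remark}
The bound on the weights can be dropped, if time and space are measured in the length of the input. Using \cite{R08}, find the least $b$ such that $s$ and $t$ are connected by edges of weight at most $b$. Then $b\le d_G(s,t)\le nb$. Delete the edges heavier than $nb$. If $\eps b/n\ge1$, round the remaining weights up to multiples of the largest power of 2 not exceeding $\eps b/n$. In this unit the weights are $O(n^2/\eps)$, and $d_G(s,t)$ has grown by a factor of at most $1+\eps$.
\end{remark}

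\begin{thebibliography}{AKLLR79}
\small

\bibitem[AKLLR79]{AKLLR79} R.~Aleliunas, R.~Karp, R.~Lipton, L.~Lov\'asz and C.~Rackoff. Random walks, universal traversal sequences, and the complexity of maze problems. FOCS, 1979.

\bibitem[ASZ20]{ASZ20} A.~Andoni, C.~Stein and P.~Zhong. Parallel approximate undirected shortest paths via low hop emulators. STOC, 2020.

\bibitem[Aro98]{A98} S.~Arora. Polynomial time approximation schemes for Euclidean traveling salesman and other geometric problems. {\em J. ACM} 45(5), 1998.

\bibitem[BBRS98]{BBRS98} G.~Barnes, J.~Buss, W.~Ruzzo and B.~Schieber. A sublinear space, polynomial time algorithm for directed $s$-$t$ connectivity. {\em SIAM J. Comput.} 27(5), 1998.

\bibitem[CDKMR26]{CDKMR26} P.~Chmel, A.~Dudeja, M.~Kouck\'y, I.~Mertz and N.~Rajgopal. Frontier space-time algorithms using only full memory. arXiv:2602.21089, 2026.

\bibitem[CHL01]{CHL01} K.~W.~Chong, Y.~Han and T.~W.~Lam. Concurrent threads and optimal parallel minimum spanning trees algorithm. {\em J. ACM} 48(2), 2001.

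\bibitem[Coh00]{C00} E.~Cohen. Polylog-time and near-linear work approximation scheme for undirected shortest paths. {\em J. ACM} 47(1), 2000.

\bibitem[EPA99]{EPA99} J.~Edmonds, C.~K.~Poon and D.~Achlioptas. Tight lower bounds for $st$-connectivity on the NNJAG model. {\em SIAM J. Comput.} 28(6), 1999.

\bibitem[EN17]{EN17} M.~Elkin and O.~Neiman. Linear-size hopsets with small hopbound, and distributed routing with low memory. arXiv, April 2017.

\bibitem[FRT04]{FRT04} J.~Fakcharoenphol, S.~Rao and K.~Talwar. A tight bound on approximating arbitrary metrics by tree metrics. {\em J. Comput. Syst. Sci.} 69(3), 2004.

\bibitem[KS97]{KS97} P.~Klein and S.~Subramanian. A randomized parallel algorithm for single-source shortest paths. {\em J. Algorithms} 25(2), 1997.

\bibitem[LMT01]{LMT01} J.-L.~Lions, Y.~Maday and G.~Turinici. R\'esolution d'EDP par un sch\'ema en temps ``parar\'eel''. {\em C. R. Acad. Sci. Paris, S\'er. I} 332(7), 2001.

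\bibitem[Nis94]{N94} N.~Nisan. ${\rm RL}\subseteq{\rm SC}$. {\em Comput. Complexity} 4, 1994.

\bibitem[Rei08]{R08} O.~Reingold. Undirected connectivity in log-space. {\em J. ACM} 55(4), 2008.

\bibitem[Sav70]{S70} W.~Savitch. Relationships between nondeterministic and deterministic tape complexities. {\em J. Comput. Syst. Sci.} 4(2), 1970.

\bibitem[Tan07]{T07} T.~Tantau. Logspace optimization problems and their approximability properties. {\em Theory Comput. Syst.} 41(2), 2007.

\bibitem[TZ06]{TZ06} M.~Thorup and U.~Zwick. Spanners and emulators with sublinear distance errors. SODA, 2006.

\end{thebibliography}

\end{document}
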